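\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\cA{{\mathcal A}}
\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\title[The Liouville property for general nonlinearities]
{On the Liouville property\\ for general nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If $f$ is positive and grows subcritically at infinity, then
$-\Delta_pu=f(u)$ can have a bounded positive solution on $\RR^n$,
or on any complete $n$-manifold of nonnegative Ricci curvature,
only if it has a radial one on $\RR^n$.
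\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
\label{sec:intro}

\noindent Let $f$ be a continuous function on $[0,\infty)$ that is
positive and locally Lipschitz on $(0,\infty)$, and let $1<p<n$.
The equation
\begin{equation}\label{PDE}
-\Delta_pu=f(u)\,,\qquad
\Delta_pu=\dv\bigl(|\nabla u|^{p-2}\nabla u\bigr)\,,
\end{equation}
has the {\em Liouville property} if it admits no bounded positive
solution on $\RR^n$. Blow-up proofs of a priori estimates
rest on this property. For $f(t)=t^q$ it holds exactly when
$q<p^*-1$, where $p^*=np/(n-p)$. This was proved by Gidas and Spruck
for $p=2$~\cite{GS}, and by Serrin and Zou in general~\cite{SZ}.

For other nonlinearities, a number of sufficient conditions are known.
The integral identities of~\cite{GS,SZ} require $t^{-q}f(t)$ to be
nonincreasing for some $q<p^*-1$. They have been carried over to
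manifolds and to convex cones, see for instance~\cite{HSW,CDGL}.
For $p=2$, moving planes and moving spheres reach the endpoint
$q=p^*-1$~\cite{Bi,LZ}. Still for $p=2$, Quittner and Souplet~\cite{QS}
replaced monotonicity with a weaker integral condition. Their main
hypothesis is a uniformly strict form of
\begin{equation}\label{eq:QS}
t^{1-\sigma}f(t)\le \frac{n}{n-p}\int_0^t s^{-\sigma}f(s)\,ds\,,
\qquad \sigma=\frac{n(p-1)}{n-p}\,.
\end{equation}
They compare the available methods on a one-parameter family of
nonlinearities, and for a whole interval of parameters none of the
methods decides whether a solution exists.

There is one evident necessary condition for the Liouville property:
the equation must have no positive {\em radial} solution. This is a
condition on an ordinary differential equation. It depends on the
global shape of $f$, and it can fail even if $f$ behaves like a
subcritical power both at zero and at infinity. Is it also sufficient?
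To our knowledge, this has been open even for the Laplacian.
Symmetry theorems for ground states do not answer the question,
because a bounded solution need not decay, and need not be radial:
it may depend on fewer than $n$ variables.

We show that the answer is yes whenever $f$ is subcritical at infinity,
in the sense that
\begin{equation}\label{eq:growth}
\limsup_{t\to\infty}\frac{tf(t)}{F(t)}<p^*\,,\qquad
F(t)=\int_0^tf(s)\,ds\,.
\end{equation}
Nothing more is assumed about $f$ near zero or on bounded intervals.
Since the proof uses no reflections, it works on manifolds.
Throughout the paper, $X$ is a complete connected Riemannian manifold
of dimension $n$, without boundary, whose Ricci curvature is nonnegative.

\begin{Theorem}\label{main}
Let $f$ satisfy \eqref{eq:growth}. If \eqref{PDE} has a bounded
positive solution $u$ on $X$, then it has a positive radial solution
on $\RR^n$. Among these radial solutions there is one, $U(|x|)$, for
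which $U(0)$ is largest, and
\begin{equation}\label{eq:main}
\sup_X u\le U(0)\,.
\end{equation}
\end{Theorem}

With $X=\RR^n$, the theorem says that the Liouville property is
equivalent to its radial version. If $f$ is asymptotic at infinity to
$t^q$ with $p-1<q<p^*-1$, the equivalence extends to solutions that
are not assumed to be bounded (Corollary~\ref{cor:all}).
The bound \eqref{eq:main} is attained in only one way.

\begin{Theorem}\label{rigid}
In the situation of Theorem~\ref{main}, suppose that $u(x_0)=U(0)$ at
some point $x_0$. Then $X$ is isometric to $\RR^n$, and
$u(x)=U(|x-x_0|)$.
\end{Theorem}

Without a growth condition, there is still an exact criterion for the
class of all manifolds $X$. The radial function must then be allowed
a plateau at the top.

\begin{Theorem}\label{plateau}
If \eqref{PDE} has a bounded positive solution $u$ on $X$, then there
are a radius $a\ge0$ and a positive, radially nonincreasing function
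in $C^1(\RR^n)$ that equals $\sup u$ for $|x|\le a$ and solves
\eqref{PDE} for $|x|>a$.

Conversely, if there is such a function, of any height, then
\eqref{PDE} has a bounded positive solution for some smooth complete
metric of nonnegative sectional curvature on $\RR^n$.
\end{Theorem}

For bounded solutions, the criteria listed above all follow from
Theorem~\ref{plateau}. In Corollary~\ref{cor:QS} we obtain the Liouville
property from \eqref{eq:QS} for every $p$ and every $X$, with equality
allowed, the critical power being the only exception. We also show that
for the test family of~\cite{QS}, the Liouville property persists
strictly beyond the range where \eqref{eq:QS} holds. Positive solutions
of the critical equation on $\RR^n$ are classified in~\cite{CGS} for
$p=2$; for general $p$ see~\cite{Le} and the references there, and for
results on manifolds see~\cite{CM,CFP}. For that equation our method
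gives rigidity only when $u$ attains its supremum. We do not know
whether \eqref{eq:growth} is needed for the existence statement of
Theorem~\ref{main} when $X=\RR^n$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Outline of the proof}

The idea of a Lipschitz radius function comes from the work of Burchard and Ferone on extremals of the
P\'olya-Szeg\H{o} inequality~\cite{BF}, which builds on Ferone and
Volpicelli~\cite{FV}. The level sets of an extremal are
balls~\cite{BZ}. One writes the extremal as $U\circ R$, where $U$ is
the profile of its symmetric decreasing rearrangement and $R(x)$ is the
radius of the level ball through $x$. The displacement between the
centers of two level balls is then a value of
$$
|R(x)-R(y)|-|x-y|\,.
$$
Burchard and Ferone bound this quantity by the volume radius of the
critical set, after reducing to the case where that set consists of
plateaus. Thus $R$ is $1$-Lipschitz up to an error measured by the size
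of the plateaus, and when they disappear the balls are concentric.

We define a radius function for a solution $u$ of \eqref{PDE}, with
$M=\sup u$. Its level sets may have infinite volume, so there is no
rearrangement to supply $U$. We use instead a radial function that has
a plateau of radius $a$ at height $M$, leaves the plateau with slope
$-b$, and then solves \eqref{PDE}. The central estimate is that the
radius function $R=U^{-1}\circ u$ satisfies
\begin{equation}\label{eq:lip}
|R(x)-R(y)|\le d(x,y)\qquad (x,y\in X)\,.
\end{equation}
This holds for very steep profiles. We show that it survives every
continuous deformation of $(a,b)$ during which $U$ keeps reaching zero
at a finite radius. The task is then to shrink the plateau to a point.
This can be done along the radial solutions of height greater than $M$
(Theorem~\ref{main}), or along the profiles with $b$ close to zero
(Theorem~\ref{plateau}), unless one meets a positive profile on the way.

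The proof of \eqref{eq:lip} differs from the one in~\cite{BF}.
It is a gradient comparison of the kind introduced by Modica~\cite{Mo}
for semilinear equations, and by Kr\"oger~\cite{Kr} and Bakry and
Qian~\cite{BQ} for eigenfunctions; see~\cite{Va,AX} for quasilinear
versions, and~\cite{ABM} for a related use of radius functions.
From~\cite{BQ,Va} we also borrow the device of giving the profile a
dimension $N$ slightly larger than $n$.

The extra dimension serves a second purpose. Once the plateau is gone,
\eqref{eq:lip} says that $u$ descends from its supremum no faster than
the radial solution in dimension $N$. Laplacian comparison forces it to
descend, in some direction, as fast as the radial solution in dimension
$n$. For $N>n$ these statements are incompatible. We conclude that the
deformation cannot be completed in any dimension $N>n$, which means that
the radial solution of height $M$ in dimension $n$ stays positive.

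Profiles are studied in Section~\ref{sec:def}, and \eqref{eq:lip} is
established in Section~\ref{sec:lip}. The theorems are deduced in
Section~\ref{sec:main}, and Section~\ref{sec:explicit} contains
the applications.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Notation and preliminary results}
\label{sec:def}

We write $p'=p/(p-1)$, and likewise $n'$ and $N'$. The distance on $X$
is $d(x,y)$, and $B_r(x)$ is a geodesic ball. Solutions are understood
in the weak sense. A bounded positive solution is locally of class
$C^{1,\alpha}$~\cite{To}, and by Schauder theory it is of class $C^2$
where its gradient does not vanish. We use two standard consequences of
$\Ric\ge0$. Balls have at most Euclidean volume, with equality for all
radii only in $\RR^n$; and the distance $d$ from a point satisfies
$\Delta(d^2/2)\le n$ weakly on $X$.

Extend $f$ by the constant $f(0)$ to $t<0$. Let $N\ge n$ be real,
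$M>0$, and $a,b\ge0$, with $b=0$ if $a=0$. The {\em profile} with data
$(N,M,a,b)$ is the decreasing function $U\in C^1([a,\infty))$ with
$U(a)=M$ and
\begin{equation}\label{eq:profile}
r^{N-1}|U'(r)|^{p-1}=a^{N-1}b^{p-1}+\int_a^r s^{N-1}f(U(s))\,ds\,.
\end{equation}
Note that $U'<0$ on $(a,\infty)$. Hence a profile is either
{\em positive}, or it takes negative values, in which case we say that
it {\em terminates}. The profile with data $(n,\lambda,0,0)$ is denoted
by $U_\lambda$. The positive radial solutions on $\RR^n$ are exactly
the functions $U_\lambda(|x|)$ with $U_\lambda$ positive.

\begin{lemma}\label{lem:ode}
The profile exists and is unique. The function $s\mapsto U(a+s)$
depends continuously on the data, locally uniformly on $[0,\infty)$.
So does its derivative on $(0,\infty)$, and up to $s=0$ if $a>0$.
In particular, termination is an open condition on the data.
\end{lemma}

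\begin{proof}
Since $f$ is bounded on $(-\infty,M]$, \eqref{eq:profile} gives
$|U'(a+s)|^{p-1}\le b^{p-1}+Cs$, and existence follows from Schauder's
fixed point theorem. Suppose two solutions stay above $t>0$ on $[a,r]$,
and differ there by at most $\delta$. If $L$ is a Lipschitz constant of
$\log f$ on $[t,M]$, then the ratio of the right hand sides of
\eqref{eq:profile} lies between $e^{-L\delta}$ and $e^{L\delta}$.
The derivatives therefore differ by at most $C\delta$. By Gronwall's
lemma the solutions agree up to their first zero, and beyond it $f$ is
constant. Continuity follows from uniqueness, the Arzel\`a-Ascoli
theorem, and \eqref{eq:profile}.
\end{proof}

Set $m_N=(N-p)/(p-1)$ and $m=m_n$.

\begin{lemma}\label{lem:positive}
A positive profile tends to zero at infinity and satisfies
\begin{equation}\label{eq:decay}
r|U'(r)|\le m_N\,U(r)\qquad (r\ge a)\,.
\end{equation}
If $N=n$, then $a<a_0$ for a constant $a_0$ that depends only on $n$,
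$p$, $M$, and the minimum of $f$ on $[M/2,M]$.
\end{lemma}

\begin{proof}
By \eqref{eq:profile}, $|U'(s)|\ge|U'(r)|(r/s)^{m_N+1}$ for $s\ge r$.
Integration over $s$ gives \eqref{eq:decay}. If $U$ had a positive
limit, then $|U'|$ would be unbounded by \eqref{eq:profile}, contrary
to \eqref{eq:decay}. Now let $N=n$ and $a>0$. Since $|U'|\le mM/a$, we
have $U\ge M/2$ up to the radius $a+a/(2m)$. At that radius
\eqref{eq:profile} yields $ca\le|U'|^{p-1}\le(mM/a)^{p-1}$, which
bounds~$a$.
\end{proof}

Fix $M$. The pairs $(a,b)\in(0,\infty)^2$ for which the profile with
data $(N,M,a,b)$ terminates form an open set. By \eqref{eq:decay}, it
contains the connected set $\{ab>m_NM\}$. We denote by $\Gamma_N$ the
{\em connected component} that contains $\{ab>m_NM\}$.
Lemma~\ref{lem:positive} shows that
\begin{equation}\label{eq:Gamma}
\bigl\{(a,b)\in(0,\infty)^2:\ ab>mM\ \text{ or }\ a\ge a_0\bigr\}
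\subset\Gamma_n\,.
\end{equation}
Moreover,
\begin{equation}\label{eq:raise}
(a,b)\in\Gamma_n\quad\Longrightarrow\quad
(a,b)\in\Gamma_N\ \text{ for all $N>n$ close to $n$}\,.
\end{equation}
Indeed, $(a,b)$ can be joined within $\Gamma_n$ to $\{ab>m_{n+1}M\}$
by a compact path, and the profiles along this path still terminate
when $N$ is close to $n$.

For $\lambda>M$, let $a(\lambda)$ be the radius where $U_\lambda=M$,
and let $b(\lambda)$ be the value of $|U_\lambda'|$ there. Beyond that
radius, $U_\lambda$ is the profile with data
$(n,M,a(\lambda),b(\lambda))$. The next lemma is the only place where
the growth condition enters.

\begin{lemma}\label{lem:high}
If $f$ satisfies \eqref{eq:growth}, then
$(a(\lambda),b(\lambda))\in\Gamma_n$ for all large $\lambda$.
In particular, $U_\lambda$ terminates for all large $\lambda$.
\end{lemma}

\begin{proof}
Let $\lambda\ge4M$ be such that $(a,b)=(a(\lambda),b(\lambda))$ does
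not lie in $\Gamma_n$, and write $U=U_\lambda$. By \eqref{eq:Gamma},
$a<a_0$ and $ab\le mM$. Pohozaev's identity
$$
\frac{d}{dr}\Bigl[r^nF(U)+\frac{r^{n-1}|U'|^{p-1}}{p'}
\bigl(r|U'|-mU\bigr)\Bigr]
=nr^{n-1}\Bigl(F(U)-\frac{Uf(U)}{p^*}\Bigr)
$$
therefore implies
$$
n\int_0^a\Bigl(F(U)-\frac{Uf(U)}{p^*}\Bigr)r^{n-1}\,dr\le a_0^nF(M)\,.
$$
Choose $q\in(p,p^*)$ such that $tf(t)\le qF(t)$ for large $t$. Then, for
$t\ge M$,
$$
F(t)-\frac{tf(t)}{p^*}\ge\Bigl(\frac1q-\frac1{p^*}\Bigr)tf(t)-C\,,
\qquad f(t)\le Ct^{q-1}\,.
$$
Here and below the constants do not depend on $\lambda$. The first
inequality gives
$$
\int_0^a|U'|^p\,r^{n-1}dr=\int_0^a(U-M)f(U)\,r^{n-1}dr\le C\,.
$$
The second gives $|U'|^{p-1}\le C\lambda^{q-1}r$ on $[0,a]$, so that
$U\ge\lambda/2$ for $r\le c\lambda^{1-q/p}$. By the Sobolev inequality,
$$
C\ge\int_0^a(U-M)^{p^*}r^{n-1}dr\ge c\lambda^{p^*+n(1-q/p)}
=c\lambda^{n(p^*-q)/p}\,.
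$$
Thus $\lambda$ is bounded.
\end{proof}

Finally, we express a profile in terms of its height $t=U(r)$. Define
its {\em slope} and its {\em energy} by
$$
g(t)=|U'(r)|\,,\qquad \Lambda(t)=\frac{g(t)^p}{p'}+F(t)\,.
$$
Where $g>0$, the energy is of class $C^2$, and differentiation of
\eqref{eq:profile} gives
\begin{equation}\label{eq:Lambda}
\Lambda'=(N-1)\frac{g^{p-1}}{r}\,,\qquad
g^p\Lambda''=N'(\Lambda')^2-f\Lambda'\,.
\end{equation}
If $(a,b)\in\Gamma_N$, then $g$ and $\Lambda'$ are positive on the
{\em closed} interval $[0,M]$, and $g\in C([0,M])$ depends continuously
on $(N,a,b)$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Properties of bounded solutions}
\label{sec:lip}

In this section $u$ is a positive solution of \eqref{PDE} on $X$ with
$M=\sup u<\infty$, and the sets $\Gamma_N$ refer to this value of $M$.
Condition \eqref{eq:growth} is not assumed. Put $h=|\nabla u|$. On the
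open set $\cO=\{h>0\}$, define
$$
\nu=\frac{\nabla u}{h}\,,\qquad
\cA=\frac{I+(p-2)\,\nu\otimes\nu}{p-1}\,,\qquad
\cL\varphi=\dv\bigl(h^{p-2}\cA\nabla\varphi\bigr)\,.
$$
The eigenvalues of $\cA$ lie in $[\alpha,1/\alpha]$ for some
$\alpha=\alpha(p)>0$. Since $\cA\nu=\nu$, every $\psi\in C^2$ satisfies
\begin{equation}\label{eq:chain}
\cL\bigl(\psi(u)\bigr)=\psi''(u)h^p-\psi'(u)f(u)\,.
\end{equation}
Inequalities for $\cL$ are meant in the sense of distributions.
We abbreviate $f=f(u)$, and start from a form of Bochner's inequality
for the function
$$
E=\frac{h^p}{p'}+F(u)\in C^1(\cO)\,.
$$

\begin{lemma}\label{lem:bochner}
With $k=\partial_\nu E/h$, we have $\cL E\ge n'k^2-2fk$ on $\cO$.
\end{lemma}

\begin{proof}
The identity
$$
\dv\bigl(\nabla_YY-(\dv Y)Y\bigr)
=\tr\bigl((\nabla Y)^2\bigr)-(\dv Y)^2+\Ric(Y,Y)
$$
holds for smooth vector fields, and by approximation it holds weakly
for fields of class $C^1$. Take $Y=h^{p-2}\nabla u$. Then $\dv Y=-f$ and
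$\nabla Y=(p-1)h^{p-2}\cA\,D^2u$. Since
$\nabla E=(p-1)h^{p-1}\nabla h+f\nabla u$, we find that
$$
\nabla_YY-(\dv Y)Y=h^{p-2}\cA\nabla E\,.
$$
The endomorphism $\nabla Y$ is conjugate to the symmetric endomorphism
$S=(p-1)h^{p-2}\cA^{1/2}D^2u\,\cA^{1/2}$. We have
$\langle S\nu,\nu\rangle=k-f$ and $\tr S=-f$, so the trace of $S$ over
$\nu^\perp$ equals $-k$. Consequently
$$
\cL E\ge|S|^2-f^2\ge(k-f)^2+\frac{k^2}{n-1}-f^2=n'k^2-2fk\,.\qedhere
$$
\end{proof}

Suprema need not be attained on $X$. We compensate with a maximum
principle at infinity that relies only on volume growth, in the spirit
of~\cite{PRS}.

\begin{lemma}\label{lem:max}
Let $Z\in C^1(\cO)$. Suppose there are constants $c,C>0$ such that
$$
h\ge c\,,\qquad e^Z\le Ch^p\,,\qquad
\cL Z\ge ch^p-Ch^{p-2}|\nabla Z|^2
$$
on the set $\{Z>0\}$. Then this set is empty.
\end{lemma}

\begin{proof}
Let $K=(C+1)/\alpha$, and fix $s>\max\{n,\,p+pK\}$. The closure of
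$\{Z>0\}$ lies in $\cO$. Hence $w=(e^{KZ}-1)_+$, extended by zero, is
locally Lipschitz on $X$, and $\nabla w=K(w+1)\nabla Z$ on $\{Z>0\}$.
Test the differential inequality with $w\zeta^s$, where $\zeta\ge0$ is
Lipschitz with compact support. With all integrals taken over
$\{Z>0\}$,
\begin{align*}
c\int h^pw\,\zeta^s
&\le\int h^{p-2}w\Bigl(-|\nabla Z|^2\zeta^s
+\frac s\alpha\,\zeta^{s-1}|\nabla Z||\nabla\zeta|\Bigr)\\
&\le\Bigl(\frac{s}{2\alpha}\Bigr)^2
\int h^{p-2}w\,\zeta^{s-2}|\nabla\zeta|^2\,.
\end{align*}
H\"older's inequality with respect to the weight $h^pw$ turns this into
$$
\int h^pw\,\zeta^s\le C_1\int h^{p-s}w\,|\nabla\zeta|^s\,.
$$
By the choice of $s$, the function $h^{p-s}w$ is bounded. Let $\zeta$
equal one on a ball of radius $r$ and vanish outside the concentric
ball of radius $2r$, with $|\nabla\zeta|\le1/r$. Then the right hand
side is $O(r^{n-s})$, and $r\to\infty$ gives $w=0$.
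\end{proof}

\begin{lemma}\label{lem:bounded}
The gradient of $u$ is bounded.
\end{lemma}

\begin{proof}
Let $\psi(t)=\frac14\log(1+t)$ and $Z=\log E-\psi(u)-z$, where $z>0$
is a large constant. Lemma~\ref{lem:bochner} implies $\cL E\ge-f^2$.
Since $\nabla\log E=\nabla Z+\psi'\nabla u$,
\begin{align*}
\cL\log E&=\frac{\cL E}{E}
-h^{p-2}\langle\cA\nabla\log E,\nabla\log E\rangle\\
&\ge-\frac{f^2}{E}-2(\psi')^2h^p-\frac2\alpha h^{p-2}|\nabla Z|^2\,.
\end{align*}
We subtract \eqref{eq:chain}, and use that $\psi'f\ge0$ and
$-\psi''-2(\psi')^2=\frac18(1+t)^{-2}$, to obtain
$$
\cL Z\ge\frac{h^p}{8(1+M)^2}-\frac{f^2}{E}
-\frac2\alpha h^{p-2}|\nabla Z|^2\,.
$$
On $\{Z>0\}$ we have $E>e^z$, while $f(u)$ and $F(u)$ are bounded.
For large $z$, Lemma~\ref{lem:max} therefore applies and shows that
$Z\le0$.
\end{proof}

\begin{lemma}\label{lem:lip}
Let $N\ge n$ and $(a,b)\in\Gamma_N$, and let $U$ be the profile with
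data $(N,M,a,b)$. Then $R=U^{-1}\circ u$ satisfies \eqref{eq:lip}.
\end{lemma}

\begin{proof}
Since $|\nabla R|=h/g(u)$, we must show that the function
$$
P=E-\Lambda(u)=\frac{h^p-g(u)^p}{p'}
$$
is nonpositive. Insert $k=\Lambda'+\partial_\nu P/h$ into
Lemma~\ref{lem:bochner}, drop the square of $\partial_\nu P/h$, and
subtract \eqref{eq:chain} with $\psi=\Lambda$. This gives
$$
\cL P\ge n'(\Lambda')^2-f\Lambda'-\Lambda''h^p
+2(n'\Lambda'-f)\frac{\partial_\nu P}{h}
$$
on $\cO$. Since $h^p=g^p+p'P$, it follows from \eqref{eq:Lambda} that
\begin{equation}\label{eq:P}
\cL P\ge(n'-N')(\Lambda')^2-p'\Lambda''P
+2(n'\Lambda'-f)\frac{\partial_\nu P}{h}\,.
\end{equation}

Assume first that $N>n$, so that $n'>N'$. Let $G$ be the set of
$(a,b)\in\Gamma_N$ for which $h\le g(u)$ on $X$. It is relatively
closed. It is also nonempty: the profile with $a=1$ satisfies
$|U'|\ge2^{-m_N-1}b$ on $[1,2]$, so for large $b$ it reaches zero in
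that interval, and $(1,b)\in G$ by Lemma~\ref{lem:bounded}.

To see that $G$ is open, let $(a,b)\in G$. On $[0,M]$, the functions
$g$, $\Lambda'$ and $\Lambda''$ are continuous, and the first two are
positive. If $\delta>0$ is small, then on $\{P>-\delta\}$ we have
$|P|<\delta$, and $h$ lies between two positive constants.
On this set, \eqref{eq:P} yields
$$
\cL P\ge c_0-C_0\delta-C_0|\nabla P|\ge\frac{c_0}{2}-C_1|\nabla P|^2\,,
$$
where the positive constants do not depend on $\delta$.
Lemma~\ref{lem:max} with $Z=P+\delta$ shows that
$h^p\le g(u)^p-p'\delta$ on $X$. Since $g\in C([0,M])$ depends
continuously on $(a,b)$, a neighborhood of $(a,b)$ lies in $G$.
By connectedness, $G=\Gamma_N$.

The case $N=n$ follows from \eqref{eq:raise} by letting $N$ decrease
to $n$.
\end{proof}

The remaining two lemmas describe what happens when the plateau can be
shrunk to a point.

\begin{lemma}\label{lem:top}
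If $(0,0)$ lies in the closure of $\Gamma_n$, then $U_M$ is positive,
and $R=U_M^{-1}\circ u$ satisfies \eqref{eq:lip}.
\end{lemma}

\begin{proof}
The Lipschitz bound follows from Lemmas~\ref{lem:lip}
and~\ref{lem:ode} by taking a limit. Suppose that $U_M$ terminates.
Then there is $\delta>0$ such that all profiles with height $M$,
$n\le N<n+\delta$, and $(a,b)\in(0,\delta)^2$ terminate. The square
$(0,\delta)^2$ meets $\Gamma_n$. By \eqref{eq:raise} it meets
$\Gamma_N$ for some $N\in(n,n+\delta)$, and being connected it is
contained in $\Gamma_N$. Let $V$ be the profile with data $(N,M,0,0)$.
Passing to the limit in Lemma~\ref{lem:lip} once more, we see that
$V^{-1}\circ u$ is $1$-Lipschitz.

Given a small $r>0$, choose $x\in X$ with $u(x)\ge V(r^2)$. Then
$u\ge V(r+r^2)$ on the closure of $B_r(x)$. Let $\mu$ be the minimum of
$f$ on $[V(r+r^2),M]$, write $d=d(x,\cdot)$, and set
$$
w=V(r+r^2)+\Bigl(\frac\mu n\Bigr)^{\frac1{p-1}}\,
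\frac{r^{p'}-d^{p'}}{p'}\,.
$$
Then $-\Delta_pw=\frac\mu n\Delta(d^2/2)\le\mu\le-\Delta_pu$ in
$B_r(x)$, and $w\le u$ on the boundary. Testing with $(w-u)_+$ shows
that $w(x)\le u(x)\le M$. On the other hand, by \eqref{eq:profile},
$$
w(x)=M+\Bigl[\Bigl(\frac{f(M)}{n}\Bigr)^{\frac1{p-1}}
-\Bigl(\frac{f(M)}{N}\Bigr)^{\frac1{p-1}}+o(1)\Bigr]\frac{r^{p'}}{p'}
$$
as $r\to0$. Since $N>n$, this is a contradiction.
\end{proof}

\begin{lemma}\label{lem:concentric}
If $(0,0)$ lies in the closure of $\Gamma_n$ and $u(x_0)=M$, then $X$
is isometric to $\RR^n$ and $u(x)=U_M(|x-x_0|)$.
\end{lemma}

\begin{proof}
Write $U=U_M$, $R=U^{-1}\circ u$, $d=d(x_0,\cdot)$, and $v=U(d)$.
By Lemma~\ref{lem:top} we have $R\le d$, that is, $v\le u$.
Fix $r_0$ below the injectivity radius at $x_0$. On $B_{r_0}(x_0)$,
Laplacian comparison gives $-\Delta_pv\le f(v)$.

We first show that $u=v$ on this ball. Let $L$ be a Lipschitz constant
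of $\log f$ on $[M/2,M]$, and take $r<r_0$ so small that $\tau=M-U(r)$
satisfies $\tau\le M/2$ and $2L\tau\le p-1$. Suppose that $u>v$ on
$\partial B_r(x_0)$. For small $\eps>0$, the function
$$
w=v+\eps(M-v)+\eps\tau
$$
is then also below $u$ on $\partial B_r(x_0)$. On the part of
$B_r(x_0)$ where $u<w$, we have $0\le u-v\le2\eps\tau$, and hence
$$
-\Delta_pw\le(1-\eps)^{p-1}f(v)\le e^{-2L\eps\tau}f(v)\le f(u)\,.
$$
Testing with $(w-u)_+$ gives $w\le u$ in $B_r(x_0)$, which is false at
$x_0$. Thus $u=v$ at some point of $B_{r_0}(x_0)\setminus\{x_0\}$.
At any such point $\nabla u=\nabla v\ne0$. Nearby, $u-v\ge0$ is
therefore a supersolution of a linear, uniformly elliptic equation with
bounded coefficients, and it vanishes by the weak Harnack
inequality~\cite[Theorem 8.18]{GT}. As the punctured ball is connected,
$R=d$ on $B_{r_0}(x_0)$.

Let $\Omega$ be the component of $\{u<M\}$ that contains the punctured
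ball, and form $P$ with the profile $U$. Then $P\le0$ on $\Omega$, with
equality on the punctured ball. Near any zero of $P$ in $\Omega$ we
have $h>0$, and \eqref{eq:P} holds with $N=n$. By the weak Harnack
inequality the zero set of $P$ is open, and so $|\nabla R|=1$
throughout $\Omega$. The integral curves of $\nabla R$ are thus
geodesics of unit speed. They remain in $\Omega$ for all later times,
because $R$ increases along them and vanishes on $\partial\Omega$.
Every unit speed geodesic $\gamma$ issuing from $x_0$ starts as such a
curve. Hence $s=R(\gamma(s))\le d(\gamma(s))\le s$ for all $s>0$.
It follows that $x_0$ has empty cut locus and $R=d$ on $X$: the level
sets of $u$ are concentric balls. Now \eqref{PDE} reduces to
$\Delta d=(n-1)/d$. The balls about $x_0$ therefore have Euclidean
volume, and $X$ is isometric to $\RR^n$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
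\section{Proof of the main results}
\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $M=\sup u$, and let $I$ be the set of $\lambda>0$ for which
$U_\lambda$ is positive. It is relatively closed in $(0,\infty)$ by
Lemma~\ref{lem:ode}, and bounded by Lemma~\ref{lem:high}. It suffices
to show that $I$ meets $[M,\infty)$.

Suppose that $I$ does not meet $(M,\infty)$. Then
$\lambda\mapsto(a(\lambda),b(\lambda))$, for $\lambda>M$, is a
continuous curve of data whose profiles terminate. It meets the
component $\Gamma_n$ by Lemma~\ref{lem:high}, and so it lies entirely
in $\Gamma_n$. The curve tends to $(0,0)$ as $\lambda$ decreases to
$M$. By Lemma~\ref{lem:top}, $M\in I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
By \eqref{eq:main} we have $u(x_0)=M=\max I$. As we have just seen,
$(0,0)$ then lies in the closure of $\Gamma_n$, and
Lemma~\ref{lem:concentric} applies.
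\end{proof}

\begin{proof}[Proof of Theorem~\ref{plateau}]
The functions in the statement are given by the positive profiles with
data $(n,M,a,0)$, where $a\ge0$. Let $M=\sup u$, and suppose that these
profiles terminate for all $a>0$. For each $\delta\in(0,a_0)$,
Lemma~\ref{lem:ode} and compactness provide $\beta>0$ such that the
profiles with $(a,b)\in[\delta,a_0]\times(0,\beta)$ terminate. This
rectangle is connected, and it meets $\Gamma_n$ by \eqref{eq:Gamma}.
Hence it lies in $\Gamma_n$. Since $\delta$ is arbitrary, $(0,0)$ lies
in the closure of $\Gamma_n$, and the profile with $a=0$ is positive
by Lemma~\ref{lem:top}.

For the converse, let $U$ be a positive profile with data $(n,M,a,0)$.
If $a=0$, the Euclidean metric will do. If $a>0$, we place $U$ on a thin
cone and close it with a small cap. The function $|U'|^{p-1}$ is of
class $C^1$, and at $a$ it vanishes with derivative $f(M)>0$.
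Near $a$ it thus has a continuous inverse $r(\eta)\ge a$, defined for
$0\le\eta\le\eta_0$. Fix $\eps\in(0,a)$ with
$$
\eps\max_{[0,2M]}f\le\eta_0\,,\qquad \eps\,\eta_0^{1/(p-1)}\le M\,.
$$
Let $\chi$ be smooth and concave on $[0,\infty)$, with $\chi(s)=s$ near
zero and $\chi(s)=1/2$ for $s\ge1$. Put
$$
\ell_\eta(s)=\theta s+(1-\theta)\,\eps\,\chi(s/\eps)\,,\qquad
\theta=\frac{\eps}{2r(\eta)-\eps}\in(0,1)\,.
$$
Then $\ell_\eta(s)=s$ near zero, and
$\ell_\eta(s)=\theta\,(s-\eps+r(\eta))$ for $s\ge\eps$. Since
$\ell_\eta''\le0$ and $0<\ell_\eta'\le1$, the rotationally symmetric
metric $ds^2+\ell_\eta(s)^2d\omega^2$ on $\RR^n$ is smooth and complete,
with nonnegative sectional curvature.

For $v\in C([0,\eps])$ with $0\le v\le2M$ and $\eta\in[0,\eta_0]$,
define
\begin{align*}
Y(s)&=\ell_\eta(s)^{1-n}\int_0^s\ell_\eta^{\,n-1}f(v)\,,\\
\tilde v(s)&=U(r(\eta))+\int_s^\eps Y^{1/(p-1)}\,.
\end{align*}
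By the choice of $\eps$, we have $0\le Y\le\eta_0$ and
$0<\tilde v\le2M$. The map $(v,\eta)\mapsto(\tilde v,Y(\eps))$ is
continuous and compact, so it has a fixed point $(v,\eta)$ by Schauder's
theorem. Extend $v$ by $U(s-\eps+r(\eta))$ for $s\ge\eps$. The values
and the derivatives match at $s=\eps$, and $v(s)$ is a bounded positive
solution of \eqref{PDE} for the metric determined by $\ell_\eta$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Unbounded solutions and explicit criteria}
\label{sec:explicit}

We close with two consequences and an example. The first removes the
assumption of boundedness on $\RR^n$.

\begin{corollary}\label{cor:all}
Suppose that $t^{-q}f(t)$ has a finite positive limit as $t\to\infty$,
where $p-1<q<p^*-1$. Then \eqref{PDE} has a positive solution in
$C^1(\RR^n)$ if and only if it has a positive radial solution.
\end{corollary}

\begin{proof}
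For such $f$, Pol\'a\v{c}ik, Quittner and Souplet
proved that every nonnegative solution on a domain
$\Omega\subset\RR^n$ satisfies
$$
u(x)\le C\bigl(1+{\rm dist}(x,\partial\Omega)^{-p/(q+1-p)}\bigr)\,,
$$
with $C$ independent of $u$ and $\Omega$
\cite[Theorems 2.1 and 3.1]{PQS}. Entire solutions are therefore
bounded. Since $tf(t)/F(t)\to q+1<p^*$, Theorem~\ref{main} applies.
\end{proof}

Next we return to condition \eqref{eq:QS}, where the integral is
allowed to be infinite. If $t^{1-p^*}f(t)$ is nonincreasing, then $f$
satisfies Pohozaev's condition $tf(t)\le p^*F(t)$. That condition in
turn implies \eqref{eq:QS}: it makes $t^{-p^*}F(t)$ nonincreasing, and
since $p^*-\sigma=n/(n-p)$,
$$
\int_0^ts^{-\sigma}f(s)\,ds
=t^{-\sigma}F(t)+\sigma\int_0^ts^{-\sigma-1}F(s)\,ds
\ge\frac{n-p}{n}\,p^*\,t^{-\sigma}F(t)\,.
$$

\begin{corollary}\label{cor:QS}
Let $u$ be a positive solution of \eqref{PDE} on $X$ with
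$M=\sup u<\infty$. If \eqref{eq:QS} holds for $0<t<M$, then
$f(t)=c\,t^{p^*-1}$ on $[0,M]$ for some $c>0$. If, in addition, $u$
attains its supremum, then $X$ is isometric to $\RR^n$ and $u$ is
radial.
\end{corollary}

\begin{proof}
Let $U$ be any positive profile with data $(n,M,a,0)$. There is at
least one, by Theorem~\ref{plateau}. We will show that $a=0$ and that
$f$ is the critical power. Set
$$
y=\frac{|U'|^{p-1}}{r}\,,\qquad D=U-\frac{r|U'|}{m}\,,\qquad
\varphi(t)=\int_0^ts^{-\sigma}f(s)\,ds\,.
$$
Then $0\le D\le U$ by \eqref{eq:decay}, and \eqref{eq:profile} gives
\begin{equation}\label{eq:yD}
(r^ny)'=r^{n-1}f(U)\,,\qquad D'=-\frac{f(U)\,|U'|}{(n-p)\,y}\,.
\end{equation}
Since $(r^ny)^{n/(n-p)}=r^n(r|U'|)^\sigma$, we have
$$
(r^ny)^{-\frac{n}{n-p}}\,(r^ny)'
=\frac{f(U)|U'|}{(r|U'|)^{\sigma+1}}
\ge\frac{f(U)|U'|}{(mU)^{\sigma+1}}\,.
$$
The left hand side is integrable at infinity. Thus $t^{-\sigma-1}f(t)$
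is integrable at zero (for $p=2$, compare~\cite{AGQ}). In particular
$\varphi$ is finite, and $\varphi(t)=o(t)$ as $t\to0$.

We use a radial version of the Gidas-Spruck identity, with the
auxiliary function $\varphi$ of~\cite{QS}. Let
$$
J=r^ny\,\bigl(\varphi(U)-(n-p)\,U^{-\sigma}yD\bigr)\,,
$$
which vanishes at $r=a$. Using \eqref{eq:yD} and
$\sigma r|U'|=n(U-D)$, we compute
\begin{align*}
r^{1-n}J'&=n(n-p)\,U^{1-\sigma}
\Bigl(\frac{yD}{U}-\frac{f(U)}{n}\Bigr)^2\\
&\qquad+f(U)\Bigl(\varphi(U)-\frac{n-p}{n}\,U^{1-\sigma}f(U)\Bigr)\,.
\end{align*}
Both terms are nonnegative, so $J$ is nonnegative and nondecreasing.
It follows that
$$
\Bigl(\frac{D}{\varphi(U)}\Bigr)'
=-\frac{f(U)\,|U'|\,J}{(n-p)\,r^ny^2\,\varphi(U)^2}\le0\,,
$$
and hence $D=O(\varphi(U))=o(U)$ at infinity. This means that
$r|U'|/U\to m$, so that $U=r^{-m+o(1)}$ and $r^ny=r^{o(1)}$. Therefore
$J\le r^ny\,\varphi(U)\to0$, and $J$ vanishes identically.

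So do the two terms in $J'$. The second gives
$t\varphi'(t)=\frac{n}{n-p}\varphi(t)$ on $(0,M)$, which identifies $f$.
The first gives $y\to f(M)/n$ as $r\to a$. Since $U'(a)=0$, this forces
$a=0$. All profiles with data $(n,M,a,0)$ and $a>0$ thus terminate.
As in the proof of Theorem~\ref{plateau}, $(0,0)$ lies in the closure
of $\Gamma_n$, and the last claim follows from
Lemma~\ref{lem:concentric}.
\end{proof}

The test family of Quittner and Souplet is
$$
f_K(t)=\bigl(K+\min\{1,t^{q-1}\}\bigr)\,t^q\,,\qquad K>0\,,
$$
with $p=2$, $n\ge3$, and $\sigma=\frac{n}{n-2}<q<\frac{n+2}{n-2}$. Put
$$
K_0=\frac{(n-2)q-n}{2q}\,,\qquad
K_1=\frac{2(q-\sigma)(q+1-\sigma)}{(2\sigma-1-q)(2q-\sigma)}\,.
$$
For $K\le K_0$ there is an explicit solution of Lin and Ni~\cite{LN},
of the form $\lambda(1+\mu|x|^2)^{-1/(q-1)}$ with
$\lambda^{q-1}=K/K_0$. A direct calculation shows that \eqref{eq:QS}
holds at a point $t\le1$ exactly when $K\ge K_1t^{q-1}$, and that it
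holds for all $t>0$ exactly when $K\ge K_1$.

Let $\mathcal K$ be the set of $K>0$ for which $-\Delta u=f_K(u)$ has
a positive solution on $\RR^n$. By Corollary~\ref{cor:all}, membership
in $\mathcal K$ is decided by the radial equation, including throughout
the gap $K_0<K\le K_1$. Corollary~\ref{cor:QS} shows that
$\mathcal K\subset(0,K_1)$, and that a positive radial solution has
height at least $(K/K_1)^{1/(q-1)}$. The proof of Lemma~\ref{lem:high},
with $M=1$, bounds these heights from above, locally uniformly in $K$.
Applying the Arzel\`a-Ascoli theorem to \eqref{eq:profile}, we conclude
that $\mathcal K$ is relatively closed in $(0,\infty)$. Hence
$$
K_0\le\max\mathcal K<K_1\,.
$$
For $\max\mathcal K<K<K_1$ the equation has no positive solution,
although $f_K$ violates \eqref{eq:QS}, and with it every sufficient
condition recalled in the introduction.

\end{document}
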